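\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\del}{\partial}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\es}{\mathbin{\natural}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Compact equivalence, End Floer homology and exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 57R55; Secondary 57R57, 57R58, 57K40}

\begin{abstract}
Two smoothings of $\R^4$ are compactly equivalent if every compact subset of either embeds in the other. We show that every compact equivalence class contains continuum many diffeomorphism types with non-zero End Floer homology. In particular, no smoothing of $\R^4$ is determined by its compact subsets.
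\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that every smooth structure on $\R^4$ can be changed in continuum many ways without changing its collection of compact submanifolds. We call a smooth oriented manifold homeomorphic to $\R^4$ a \emph{homeomorph}.

\begin{definition}
For homeomorphs $R$ and $R'$, write $R\le R'$ if every compact submanifold of $R$ embeds in $R'$, preserving orientation. They are \emph{compactly equivalent} if $R\le R'\le R$. A homeomorph is \emph{small} if it is compactly equivalent to $\R^4$, and \emph{large} otherwise.
\end{definition}

This divides the classification of exotic $\R^4$'s into two problems: to find the compact equivalence classes, and to find the members of each class (see~\cite{Go5} for a review). By Taubes~\cite{Ta1} there are continuum many classes. DeMichelis and Freedman~\cite{DF} found continuum many members in the small class. Gompf (\cite{Go1}, \cite[Lemma 7.3]{Go3}) extended this to classes whose compact subsets embed in connected sums of copies of $\CPb$, and hence to the mirror images of such classes. To our knowledge there was no general result for the other classes, not even that each has a second member.

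Gadgil's End Floer homology $HE$~\cite{Ga} is suited to the second problem, as it records how the compact subsets fit together. He showed that it is non-zero for certain small exotic $\R^4$'s, and Eli, Hom and Lidman~\cite{EHL} used it to distinguish an infinite family of small ones. We shall see in Section~\ref{inv} that it is defined for all homeomorphs. Our main result is the following.

\begin{theorem}\label{main}
Every homeomorph is compactly equivalent to continuum many pairwise non-diffeomorphic homeomorphs, each with non-zero End Floer homology.
\end{theorem}

The earlier method was to take end sums $R\es S$ with small exotic $\R^4$'s $S$. This cannot succeed for every $R$, since the universal $\R^4$ of Freedman and Taylor~\cite{FT} absorbs all summands. We therefore first rebuild $R$ from its compact subsets, passing all of them through one cork.

In Section~\ref{exot} we fix compact contractible $4$-manifolds $K$ and $Z$ with the same boundary. If $K\subset X$, we write $X_Z$ for the result of replacing $K$ by $Z$.

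\begin{theorem}\label{thread}
Every homeomorph $R$ is compactly equivalent to a homeomorph $R'\supset K$ such that each compact subset of $R'_Z$ embeds in a closed symplectic manifold with $b_2^+>1$.
\end{theorem}

These symplectic manifolds may grow without bound, which obstructs the usual argument with periodic ends. We use an arithmetic invariant instead. Call a closed simply connected $4$-manifold with $b_2^+>1$ \emph{$p$-null} if all its Seiberg--Witten invariants are divisible by the prime $p$.

\begin{definition}\label{invis}
An embedding of $K$ in an open $4$-manifold $Y$ is \emph{invisible mod $p$} if there is a compact submanifold $C$, with $K\subset \Int C\subset Y$, such that the following holds. For every embedding of $C$ in a closed simply connected $X$ with $b_2^+>1$, the manifold $X$ is $p$-null if and only if $X_Z$ is.
\end{definition}

\begin{theorem}\label{primes}
Let $R'$ be the manifold constructed for Theorem~\ref{thread}. For every infinite set of primes $\PP$ there is a small homeomorph $S_\PP\supset K$ such that this copy of $K$ in $R'_Z\es S_\PP$ is invisible mod $p$ exactly when $p\in\PP$.
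\end{theorem}

It is the set $\PP$ that distinguishes the manifolds in Theorem~\ref{main}. We do not compute their End Floer homology beyond showing that it is non-zero.

The topological tools we use are Wall's stabilisation~\cite{Wa}, Casson's finger moves~\cite{Ca} and Quinn's handle straightening~\cite{Qu}. Passing handles through a cork goes back, for compact $2$-handlebodies, to Akbulut and Yasui~\cite{AY}, and Bennett~\cite{Be} embedded certain large $\R^4$'s in Stein surfaces. The surgeries in Section~\ref{tori} are modelled on the reverse engineering of Fintushel, Park and Stern~\cite{FPS} and on Gompf's infinite order corks~\cite{Go4}. The final counting argument is that of~\cite{DF}.

\section{Balls and blocks}\label{balls}

Manifolds are smooth and oriented. Embeddings are smooth unless called topological, and they preserve orientation in codimension zero. An embedding of a closed set means an embedding of some neighbourhood of it. The symbol $\es$ denotes boundary sum or end sum.

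A \emph{ball} is a subset of a $4$-manifold that is homeomorphic to $B^4$ and has bicollared boundary. It need not be smooth. Nested balls are topologically concentric, by the annulus theorem~\cite{Qu}. We often use the fact that homotopic embeddings of a graph in a $4$-manifold are ambient isotopic.

A \emph{block} is a connected sum of copies of $\CP$ and $\CPb$ with an open smooth ball removed. It consists of a $0$-handle and $2$-handles. It is also a regular neighbourhood of disjoint spheres of square $\pm1$ joined by arcs, and we call these its spheres. Recall that a connected sum of $S^2$-bundles over $S^2$ becomes a sum of copies of $\CP$ and $\CPb$ after adding one copy of either.

\begin{lemma}\label{wall}
Let $P_0$ and $P_1$ be compact simply connected $4$-manifolds with the same boundary. They become diffeomorphic rel boundary after suitable connected sums with copies of $\CP$ and $\CPb$.
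\end{lemma}
\begin{proof}
This is Wall's argument~\cite{Wa}. After adding summands, $P_0\cup-P_1$ has signature zero. It then bounds a $5$-manifold, which we make simply connected by surgery. Viewing this as a relative cobordism, trade away all handles except those of index $2$ and $3$. The middle level is the connected sum of either end with $S^2$-bundles.
\end{proof}

\begin{lemma}\label{extend}
Let $N$ be closed and $M$ compact with non-empty boundary, both simply connected. Let $C\subset C'\subsetneq N$ be compact, and let $i:C\to\Int M$ be an embedding. If $N-C$ and $M-i(C)$ are simply connected, then $i$ extends to an embedding $C'\to M\es\Sigma$ for some block $\Sigma$.
\end{lemma}
\begin{proof}
Choose a compact smooth neighbourhood $N_0$ of $C$ on which $i$ is defined. After drilling arcs from $N_0$, the manifolds $P_0=M-\Int i(N_0)$ and $P_1=(N-\Int N_0)\#M$ are connected. Make them simply connected by surgery on circles. These circles are null-homotopic in the complement of $C$, so the surgeries change $M$ and $N\#M$ only by adding $S^2$-bundles away from $C$. Now apply Lemma~\ref{wall}, placing the summands of $N$ outside $C'$.
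\end{proof}

We need to control how a ball meets a block. Let $Q$ be a block with $k$ two-handles. Without their attaching regions, these handles form a set $H=P\times D^2$, where $P$ is a union of $k$ copies of $\R^2$. We also regard $H$ as the subset $\R^2\times(k\text{ disjoint discs})$ of $\R^2\times\R^2$.

\begin{definition}
A \emph{marked homeomorph} is an end sum $L=L_0\es\R^4$, where $L_0$ is a homeomorph and the sum is formed away from the \emph{marking} $H\subset \R^4$. A \emph{standard ball} in $L$ is the image of a product $B^2\times B^2$ of round discs about the origin, the second containing the $k$ discs in its interior, under a homeomorphism $\R^4\to L$ that is the identity on $H$. An embedding of a subset of $L$ in a manifold containing $Q$ is \emph{adapted} to $Q$ if it is the identity on $H$ and sends no other point to $Q$.
\end{definition}

We allow $Q$ and $H$ to be empty. Thickening the $2$-handles and joining them by tubes outside $Q$ gives an adapted embedding of $\R^4$ near $Q$. If $V$ is a standard ball and $i$ is adapted, then $Q\cup i(V)$ is obtained from $Q$ by adding a partial collar and flat $1$-handles. Hence its complement in a simply connected manifold is simply connected.

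\begin{lemma}\label{push}
Let $V\subset A\subset A'$ be concentric standard balls in a marked homeomorph lying in a manifold $X$. (If $H$ is empty, we allow $V$ to be empty.) Let $C\subset X$ be a finite smooth $2$-complex missing $V\cup H$. After a diffeomorphism supported in $\Int A'-(V\cup H)$, the ball $A$ meets $C$ only within finitely many disjoint discs, each lying in $\Int A'$ and in the interior of a $2$-cell.
\end{lemma}
\begin{proof}
Take a concentric ball $A''$ between $A$ and $A'$. Subdivide $C$ so that each cell meeting $A''$ lies in $\Int A'$. The $1$-skeleton can be homotoped radially off $A$ within $\Int A''-(V\cup H)$, so it can be isotoped off $A$. Apply the inverse isotopy to $A$.
\end{proof}

We use Quinn's handle straightening theorem in the following form (\cite[2.2.2 and 2.2.4]{Qu}, \cite[\S8.1]{FQ}). Let $h$ be a topological embedding of $D^k\times\R^{4-k}$ in a $4$-manifold, smooth near the boundary, with $k\le 2$. Then there are homeomorphisms $\theta$ and $\gamma$ of the handle, compactly supported in its interior, such that $h\theta$ is smooth near $\gamma(D^k\times 0)$. For $k\le1$ one can take $\gamma$ to be the identity.

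\begin{lemma}\label{ball}
Let $L$ be a marked homeomorph, $A\subset L$ a standard ball and $U\subset\Int A$ a compact set. Let $O\subset L-(U\cup H)$ be a connected open set containing $L-(A\cup H)$. Suppose that every path in $O$ with ends outside $A$ is homotopic rel ends, in $L-(U\cup H)$, to a path outside $A$.

Let $h$ be a topological embedding of $L$ in a $4$-manifold that is smooth off a closed subset of $L$ contained in $O$. Then there are a homeomorphism $\theta$ supported in $O$ and a standard ball $V$, with $U\subset\Int V$, such that $h\theta$ is smooth near $V$.
\end{lemma}
\begin{proof}
Triangulate $O$ so finely that the third iterated star $N$ of the given closed set is closed in $L$. Apply Quinn's theorem to thin neighbourhoods of the vertices, then the edges, then the triangles, skipping simplices near which the map is already smooth. This gives homeomorphisms $\theta$ and $\gamma$, supported in $N$, such that the set $\Delta$ where $h\theta$ is not smooth lies in $\gamma(N-N^{(2)})$.

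The latter set is an open mapping cylinder neighbourhood in $N$ of a locally finite graph $\Gamma$, the image of the dual $1$-skeleton. In the smooth structure on $L$ transported by $\gamma$, the graph $\Gamma$ is piecewise smooth. By hypothesis it can be homotoped off $A$ in $L-(U\cup H)$. Hence there is a homeomorphism $\eta_1$, compactly supported in $L-(U\cup H)$, with $\eta_1(A)\cap\Gamma=\emptyset$. Pushing away from $\Gamma$ along the mapping cylinder lines gives a homeomorphism $\eta_2$, compactly supported in $O$, that moves $\eta_1(A)$ off $\Delta$. Take $V=\eta_2\eta_1(A)$.
\end{proof}

We next describe the manifolds in which our balls will be embedded. A \emph{piece} is a compact simply connected $4$-manifold with boundary $T^2\times S^1$. It is \emph{symplectic} if it is the exterior of a symplectic torus of square zero in a closed symplectic manifold.

Gluing pieces $M$ and $M'$ to the product of $T^2$ with a pair of pants gives a piece $M+M'$. Gluing $M$ to the exterior of a fibre in an elliptic $K3$ surface gives a closed simply connected manifold $\widehat M$ with $b_2^+>1$. Both operations take symplectic pieces to symplectic objects, by the symplectic sum~\cite{Go2}.

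Let $\F$ be the exterior of a fibre in $E(3)\#\CPb$, which is a symplectic piece. Let $\Phi$ be the Milnor fibre of $x^2+y^3+z^{13}$, blown up once. The complement of a nucleus in $E(3)$ is the Milnor fibre of $x^2+y^3+z^{17}$ (see~\cite{GS}), so $\Phi\subset\F$.

\begin{lemma}\label{milnor}
There is a manifold $\Phi^*$, homeomorphic to $\Phi$ rel boundary, that has $\CP\#\CPb$ as a smooth summand. There is also a block $Q_0$, with $b_2^+>0$, and a diffeomorphism $Q_0\es\Phi\to Q_0\es\Phi^*$ that is the identity on the boundary and on $H_2(Q_0)$.
\end{lemma}
\begin{proof}
The Milnor fibre has an even form of rank $24$ and signature $-16$. Its boundary $\Sigma(2,3,13)$ bounds a contractible manifold~\cite{AK}. Let $\Phi^*$ be the connected sum of that manifold with $K3\#(S^2\times S^2)\#\CPb$. It is homeomorphic to $\Phi$ rel boundary by~\cite{Fr,Bo}. As $H^3(\Phi,\del\Phi;\Z/2)=0$, the sum of this homeomorphism with the identity of enough copies of $S^2\times S^2$ is homotopic rel boundary to a diffeomorphism~\cite[\S8.6]{FQ}. These copies, together with one $\CP$, form $Q_0$.
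\end{proof}

In particular, for any piece $M$ and block $\Sigma$, the inclusion $M\subset M+n\F$ extends to a \emph{topological} embedding of $M\es\Sigma$ once $n$ is large.

We come to the main step of all our constructions. Roughly, it says that a ball can be enlarged using a block even when the block passes through something that we wish to keep. Suppose we are given the following.
\begin{itemize}
\item A piece $M$, and a compact simply connected $W\subset M$ of codimension zero that meets $\del M$ in a $3$-ball.
\item Disjoint blocks $\Sigma,Q\subset W-\del M$, possibly empty, where $\Sigma$ meets $\del W$ in a $3$-ball and $Q\subset\Int W$.
\item A homeomorph $L$ with a marking $H=P\times D^2$ (unrelated to $Q$), a standard ball $V\subset L$, and balls $B\subset\Int B'$ in $L-H$.
\item An embedding $f:L\to\Int M-Q$ with $f(L-H)\cap W\subset\Sigma$ and $f(V\cup H)\cap\Sigma=\emptyset$.
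\end{itemize}
Suppose further that we are in one of two cases.

\emph{Case I.} The marking $H$ is empty and $V\subset\Int B$. We have a compact $2$-handlebody $N(G)\subset\R^4$ with spine $G$ and $H^2(G;\Z)=0$, and an embedding $g:N(G)\to\Int W$. Both $\R^4-G$ and $W-g(G)$ are simply connected. Put $D=V\sqcup N(G)$, and let $j:D\to M$ be $f$ on $V$ and $g$ on $N(G)$.

\emph{Case II.} The map $f$ sends $(H,\del H)$ into $(W,\del W)$, and $g$ is a second such embedding of $H$ that agrees with $f$ near $\del H$. Let $G\subset H$ be the union of the discs $0\times D^2$. Both $W-f(G)$ and $W-g(G)$ are simply connected, and each disc of $g(G)$ has zero intersection number with each sphere of $\Sigma\cup Q$. Put $D=V$, and let $j:D\to M$ be $f$ on $V-H$ and $g$ on $V\cap H$.

In both cases $g(G)$ is allowed to meet the blocks.

\begin{proposition}\label{step}
Shrink $L$ to the interior of a suitable large standard ball, and let $L^+=L\es\R^4$ have the marking $H^+$ associated to $Q$. Then there are a standard ball $V^+\subset L^+$ and embeddings $e:D\to\Int V^+$ and $i^+:V^+\to M+n\F$, for some $n$, such that
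\begin{enumerate}
\item $i^+e=j$, and $i^+$ is adapted to a block isotopic to $Q$;
\item $V^+$ contains the image $B_1$ of $B$ under a diffeomorphism of $L$.
\end{enumerate}
In Case I, moreover, $e$ is the inclusion on $V$, we have $V\subset B_1$, and $e|_{N(G)}$ is isotopic in $L^+$ to the given embedding in the summand $\R^4$.
\end{proposition}
\begin{proof}
We take the ball to which $L$ is shrunk to have smooth boundary near one point~\cite{Qu}. Running a tube from this point into $W$, we extend $f$ to an embedding of $L^+$ adapted to $Q$. In Case I we place $G$ in a small smooth ball of $\R^4-H^+$ that is mapped into $W-\Sigma$. In both cases $f(G)$ now lies in $W-(\Sigma\cup Q)$.

\emph{Step 1. Matching the intersections with the blocks.}
In Case I, pushing an edge of $g(G)$ across a sphere of the blocks changes its intersection cochain with that sphere by the coboundary of the edge. Since $H^2(G)=0$, we may assume in both cases that each $2$-cell of $g(G)$ has zero intersection number with each sphere.

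Let $\pi$ be the fundamental group of the complement in $W$ of $g(G)$ and the spheres. It is normally generated by the meridians of the spheres, and also by those of the $2$-cells. A push-off of a sphere meets that sphere once and meets each $2$-cell algebraically zero times. So the meridians of the spheres are null-homologous, and $\pi$ is perfect.

A finger move of a $2$-cell through a sphere adds to $\pi$ the relation that chosen conjugates of their meridians commute~\cite{Ca}. Finitely many such moves therefore make the meridians of the $2$-cells central. The group is then abelian, hence trivial.

After an isotopy, $g(G)$ meets the blocks in parallel copies of cocores, and these occur in oppositely oriented pairs for each $2$-cell and each sphere. Create the same pattern on $f(G)$ by finger moves. Each move takes place near the union of a cocore and a \emph{guiding arc} in $W-(\Sigma\cup Q)$. The complement of $f(G)\cup\Sigma\cup Q$ in $W$ was simply connected, and it remains so.

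\emph{Step 2. Performing these finger moves inside $L^+$.}
Choose standard balls $L_1\subset L_2$ in $L$, concentric with $V$, such that $V\cup B'\subset\Int L_1$. Put
$$F=L_1-(P\times\Int D^2),\qquad V^-=V-(P\times\Int D^2).$$
By Lemma~\ref{push}, after precomposing $f$ with a diffeomorphism fixing $V\cup H$, the set $f(L_1)$ meets the cocores of $\Sigma$ only within a union $\delta$ of disjoint discs lying in $f(L_2)$.

Each $2$-cell of $G$ has an immersed dual sphere in $L^+$ that meets $G$ just once and misses $F\cup H^+\cup f^{-1}(\delta)$. In Case I it lies in the small ball around $G$. In Case II it is a large disc in a plane of $P\times0$, capped off in $L-L_2$. Let $\Lambda$ be the union of these dual spheres. Let $L_3$ be a standard ball in $L^+$ containing $L_2\cup G\cup\Lambda$.

Each cocore of $\Sigma$ shrinks within itself to a thin neighbourhood of its discs in $\delta$ and some arcs joining them. This is achieved by an isotopy of $M$ fixing $f(L_1\cup G)\cup Q$. As $M-(f(L_3)\cup Q)$ is simply connected, a further isotopy fixing $f(L_3)\cup Q$ moves the joining arcs and the guiding arcs into $f(L^+)$. By general position these arcs miss $f(\Lambda)$.

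Compose $f$ with the inverses of these isotopies. Then $f$ is still adapted and is unchanged on $L_1\cup G$. Its image now contains all the cocores and guiding arcs, and these miss $f(\Lambda)$.

The finger moves are thus an isotopy of $G$ in $L^+$, supported away from $V^-\cup\Lambda$. Call the result $G_1$. It meets $H^+$ in discs and still has the dual spheres $\Lambda$. By Lemma~\ref{push} we move $B$ within $B'$, fixing $V$ in Case I, to a ball $B_1$ that meets $G_1$ only within disjoint discs contained in $B'$. Put
$$U=V^-\cup B_1\cup G_1,\qquad O=L^+-(F\cup G_1\cup H^+).$$

\emph{Step 3. A topological embedding.}
After a further isotopy of $g$, the embeddings $f$ near $G_1$ and $g$ near $G$ agree where they meet the blocks. The identity on $(M-\Int W)\cup\Sigma\cup Q$ therefore extends over a regular neighbourhood of $f(G_1)$, carrying it to one of $g(G)$. By Step~1, both remaining regions are compact and simply connected.

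By Lemma~\ref{wall} this map extends to a diffeomorphism $\Psi:M\es A_0\to M\es A_1$, where $A_0$ and $A_1$ are blocks attached along $W\cap\del M$. Follow $\Psi f$ by a topological embedding $M\es A_1\to M+n\F$ that is the identity on $M$. We obtain an adapted topological embedding $h$ of $L^+$. It is smooth off the closed set $(\Psi f)^{-1}(A_1)$, which lies in $O$.

\emph{Step 4. The ball.}
We check the hypothesis of Lemma~\ref{ball} for a large standard ball $A\subset L^+$. The set $O$ is connected. Since $L-F$ is simply connected, a path in $O$ with ends outside $A$ can be homotoped off $A$ in $L^+-(F\cup H^+)$.

Generically this homotopy meets $G_1$ in finitely many points of its $2$-cells. These points lie outside the discs of $G_1\cap H^+$ and the discs containing $G_1\cap B_1$. The complement of these discs in each $2$-cell is connected, so we can remove each point by tubing along $G_1$ into a dual sphere. The new homotopy misses $U\cup H^+$, as required.

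Lemma~\ref{ball} gives a standard ball $V^+$ with $U\subset \Int V^+$, and an adapted embedding $i^+$ of $V^+$ that agrees with $\Psi f$ near $U$. Define $e$ by squeezing $D$, rel $V^-$, into a thin neighbourhood of $V^-\cup G$ and then applying the isotopy from $G$ to $G_1$. By construction $i^+e$ differs from $j$ by an isotopy supported in $W$. Composing $i^+$ with its inverse completes the proof.
\end{proof}

\section{Invariants for the ends of homeomorphs}\label{inv}

Gadgil~\cite{Ga} defines End Floer homology as a direct limit of reduced Heegaard Floer groups. His admissibility hypothesis ensures that the composition law of~\cite{OS1} has a single term. For homeomorphs the same holds for another reason. We use coefficients in $\Z/2$, base points along a proper ray, and the model $HF_{red}=\ker(HF^-\to HF^\infty)$.

Let $C_1\subset C_2\subset\dots$ be an exhaustion of a homeomorph $R$ by compact submanifolds with connected boundaries. Call it \emph{spaced} if there are balls $D_i$ with $C_i\subset\Int D_i$ and $D_i\subset\Int C_{i+1}$. Give each cobordism $W_{ij}=C_j-\Int C_i$ the restriction of the unique $Spin^c$ structure on $R$.

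\begin{lemma}
For a spaced exhaustion, $F_{W_{jk}}\circ F_{W_{ij}}=F_{W_{ik}}$ whenever $i<j<k$.
\end{lemma}
\begin{proof}
The region between $D_i$ and $D_j$ is homeomorphic to $S^3\times[0,1]$. So a class in $H^2(W_{ik})$ is determined by its restrictions to $D_i-\Int C_i\subset W_{ij}$ and to $C_k-\Int D_j\subset W_{jk}$. Hence only one $Spin^c$ structure occurs in the composition law.
\end{proof}

\begin{definition}
The End Floer homology $HE(R)$ is the direct limit of the groups $HF_{red}(\del C_i)$ for a spaced exhaustion.
\end{definition}

Any two spaced exhaustions have subsequences that interleave to form a spaced exhaustion, so the limit depends only on $R$. When $R$ is admissible it is the untwisted invariant of~\cite{Ga}.

\begin{lemma}\label{nonzero}
Let $K\subset R$ and $Z$ be compact contractible manifolds with the same boundary. Suppose that every ball in $R$ containing $K$ embeds in a piece $M$ such that $M$ contains a block with $b_2^+>0$ and $M_Z$ is symplectic. Then $HE(R)\neq0$.
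\end{lemma}
\begin{proof}
Take a spaced exhaustion with $C_1=K$. The relative invariants of $K$ and $Z$ in $HF^-(\del K)$ have the same image in $HF^\infty$, so their difference $x$ is a reduced class. Suppose that $x$ dies in $HF^-(\del C_i)$. Then $C_i$ and $(C_i)_Z$ have the same relative invariant.

Embed $D_i$ in a piece $M$ as in the hypothesis. Choose an admissible cut of $\widehat M$ bounding a neighbourhood of a surface of positive square outside $M$. As $C_i$ lies in a ball, the coboundary map on $H^1(\del C_i)$ vanishes, so the composition law along $\del C_i$ has a single term. The same holds after replacing $K$ by $Z$. Thus $\widehat M$ and $\widehat M_Z$ have the same Ozsv\'ath--Szab\'o invariants.

Those of $\widehat M$ vanish, since it is a connected sum of two manifolds with $b_2^+>0$~\cite{OS1}. The invariant of $\widehat M_Z$ for its canonical $Spin^c$ structure is $1$~\cite{OS2}. This is a contradiction.
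\end{proof}

To work with Definition~\ref{invis}, we need three facts about the Seiberg--Witten invariants of closed simply connected manifolds with $b_2^+>1$.
\begin{enumerate}
\item[(a)] A symplectic manifold has an invariant equal to $\pm1$~\cite{Ta2}.
\item[(b)] The invariants vanish for a connected sum of two manifolds with $b_2^+>0$. They are unchanged by connected sum with a homotopy sphere (see~\cite{GS}).
\item[(c)] Let $S\subset X_0$ be a null-homologous torus with meridian $\mu$. Let $\lambda$ be a push-off of a primitive curve on $S$ that is null-homologous in $X_0-S$, and let $X_n$ be the result of the surgery on $S$ that kills $\mu+n\lambda$. Under the natural bijections of $Spin^c$ structures,
$$SW_{X_n}=SW_{X_0}+n\,(SW_{X_1}-SW_{X_0}).$$
This is the formula of Morgan, Mrowka and Szab\'o~\cite{MMS}, in the form used in~\cite{FPS}.
\end{enumerate}
By (c), $X_p$ is $p$-null if and only if $X_0$ is.

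\section{Exotic $\R^4$'s}\label{exot}

We first fix $K$ and $Z$. Take a sum of copies of $\F$ and replace the copy of $\Phi$ in each by $\Phi^*$. With enough copies, the resulting piece $M_0$ contains the block $Q_0$.

Apply the cork theorem (\cite{CFHS,Ma,Ki}; see~\cite{MS} for the case of homology sphere boundary) to the boundary sum of these copies of $\Phi^*$. It gives a contractible $2$-handlebody $K\subset M_0$ and a contractible manifold $Z$ such that $(M_0)_Z$ is the original sum of copies of $\F$. Moreover $M_0-K$ is simply connected and $K\times[0,1]\cong B^5$. So $K$ embeds in its double $S^4$ with simply connected complement.

Now apply Case I of Proposition~\ref{step} with $N(G)=K$, $Q=Q_0$ and $\Sigma$ empty. Here $W$ is $M_0$ less a collar, joined to $\del M_0$ by a tube, and $f$ embeds $L=\R^4$ outside $W$. We obtain a standard ball $V_1\supset K$ in a marked $\R^4$, and an embedding
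$$i_1:V_1\to M_1=M_0+n\F$$
that is the identity on $K$ and is adapted to a copy of $Q_0$. Both constructions below start from $V_1$. They produce increasing unions of balls, and such unions are homeomorphs by~\cite{Br}.

\subsection{Construction of $R'$}

Let $R$ be a homeomorph, exhausted by compact sets $C_1\subset C_2\subset\dots$. Let $R\es\R^4\cong R$ have the marking associated to $Q_0$.

Suppose that we have a standard ball $V_m\subset R\es\R^4$ and an embedding $i_m:V_m\to M_m$ adapted to a copy $Q'$ of $Q_0$, where $M_m$ is the sum of $M_0$ and copies of $\F$. We construct the same data for $m+1$, together with an embedding $V_m\to\Int V_{m+1}$, such that $i_{m+1}$ extends $i_m$ and $V_{m+1}$ contains a copy of $C_m$.

Choose balls $B\subset\Int B'$ missing $H$, with $B$ containing a copy of $C_m$. Let $L$ be the interior of a standard ball containing $V_m\cup B'$. The union of $\overline L$ and $Q'$ along $H$ embeds in a closed simply connected manifold. Indeed, any ball in $R$ embeds in one (double a compact neighbourhood and surger circles outside the ball), and we take the connected sum with the closed-up $Q'$.

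Lemma~\ref{extend}, with $C=V_m\cup Q'$, now extends $i_m$ to an adapted embedding $f:\overline L\to M_m\es\Sigma$. After an isotopy fixing $i_m(V_m)\cup Q'$, its image misses an arc in $M_m$ from the $0$-handle of $Q'$ to $\del M_m$.

Let $M=M_m+r\F$. Let $W\subset M$ be the boundary sum of $Q'$ with the $r$ new copies of $\Phi$, formed using this arc and joined to $\del M$ by a tube. Let $W^*\subset M^*$ be obtained by replacing these $r$ copies of $\Phi$ by $\Phi^*$. Applying Lemma~\ref{milnor} $r$ times gives a diffeomorphism $\psi:M^*\to M$ that is the identity off $W^*$ and on $H_2(Q')$.

For $r$ large, $W^*-Q'$ contains a copy of $\Sigma$ and a disjoint copy $Q$ of $Q_0$. Joining this $\Sigma$ to $\del M_m$ by a tube, we regard $f$ as an embedding in $M^*$. Transport $f$, $\Sigma$ and $Q$ to $M$ by $\psi$, and let $g$ be the original inclusion $H\subset Q'\subset W$.

We are now in Case II of Proposition~\ref{step}, with $j=i_m$. Indeed, $g(G)$ consists of the cocores of $Q'\subset W$, and $f(G)$ is the image of the cocores of $Q'\subset W^*$, so both complements are simply connected. The spheres of $\Sigma\cup Q$ are orthogonal to $H_2(Q')$, so they have zero intersection number with the discs of $g(G)$.

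The proposition gives $V_{m+1}=V^+$ and $i_{m+1}=i^+$. As $L$ is the interior of a ball in $R\es\R^4\cong R$, we may again regard $V_{m+1}$ as a standard ball in $R\es\R^4$. This completes the induction.

Let $R'$ be the union of the balls $V_m$ under the embeddings $e$. Each $V_m$ embeds in $R$, and each $C_m$ embeds in $R'$. So $R'$ is compactly equivalent to $R$. Every compact subset of $R'_Z$ embeds in some $(M_m)_Z$, which is a sum of copies of $\F$. This proves Theorem~\ref{thread}.\qed

\subsection{A family of torus surgeries}\label{tori}

\begin{lemma}\label{family}
For every block $\Sigma$ there are pieces $N_n$, $n\in\Z$, and a knot exterior $E$ in a homology sphere, with the following properties.
\begin{enumerate}
\item $N_1$ is symplectic and $N_0$ contains $\Sigma$.
\item $E\times[0,1]$ embeds in $N_0$ with simply connected complement. The piece $N_n$ is obtained from $N_0$ by the surgery on $S=\del E$ that kills $\mu+n\lambda$. Here $\mu$ is the meridian of $S$, and $\lambda$ is a fixed primitive curve on $S$, pushed off along $E$.
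\item $E\times[0,1]$ embeds in $\R^4$ with simply connected complement, so that $S$ bounds a solid torus.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J_0$ be a fibred knot of large genus and let $J=J_0\#-J_0$. Let $Y$ be obtained by $0$-surgery on the Borromean rings $x\cup y\cup z$ with $J$ tied into $z$. Then $Y$ fibres over $\R/\Z$. The fibre is the connected sum of a torus with the closed-up fibre of $J$, and the monodromy is the identity on the torus summand.

The meridians of $x$ and $y$ are dual curves $a$ and $b$ of the torus summand, which we place in the fibres over $0$ and $1/2$. The meridian of $z$ is a section $c$ missing $a\cup b$. It lies in a torus $T=a'\times c$, where $a'$ is a parallel copy of $a$.

Give $(\R/\Z)\times Y$ its usual symplectic form, and perform the following operations on disjoint surfaces.
\begin{itemize}
\item Surger the Lagrangian torus $(\R/\Z)\times a$ so as to kill $\mu+n\lambda$, where $\mu$ is the circle factor and $\lambda$ is the meridian of $a$ in $Y$.
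\item Along the fibre over $1/2$ in $\{1/3\}\times Y$, sum with a Lefschetz fibration over $S^2$. Choose this to have a vanishing disc for $b$, and enough other vanishing cycles that the complement of the fibre and this disc is simply connected.
\item Along $\{2/3\}\times T$, sum with the $K3$ surface $E(1)\#_fE(1)$ along a fibre, so that $c$ bounds a vanishing disc. Then delete a neighbourhood of a rim torus of the $K3$ surface. The complement in the $K3$ surface of the fibre, the disc and the rim torus is simply connected.
\end{itemize}
Finally blow up once, and call the result $N_n$.

For $n=1$ the first operation is a Luttinger surgery~\cite{ADK}. The torus $\{2/3\}\times T$ is Lagrangian, and it is homologically essential as it meets $(\R/\Z)\times b$ once. The rim torus is also Lagrangian and essential. Both become symplectic after perturbing the forms~\cite{Go2}, so $N_1$ is the exterior of a symplectic torus.

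In $N_0$, the core torus $S$ of the surgery bounds $E_0=\{0\}\times(Y-\nu a)$. Cutting along $E_0$ leaves $(0,1)\times(Y-\nu a)$, modified by the last two operations. The group $\pi_1(Y-\nu a)$ is generated by $c$ and the group of the fibre over $1/2$. These are killed by the two sums, as are the meridians of the summing surfaces. So $N_0-E_0$ is simply connected. Hence $\pi_1(N_0-S)$ is generated by $\mu$ and $\lambda$ is trivial in it. It follows that every $N_n$ is a piece.

We next find $\Sigma$ in $N_0$. In the fibre over $0$, choose disjoint arcs with ends on $\del\nu a$ that miss $a'$, one running over each handle of the fibre of $J$. The product of an arc with $\R/\Z$, capped by two meridian discs of $S$, is a sphere of square zero in $N_0$.

Each arc has a dual closed curve in the fibre that misses $a$ and the other arcs. The meridian of the corresponding sphere is the difference of the push-offs of this curve to the two sides of the fibre. Each push-off slides in $\{1/3\}\times Y$ to the Lefschetz summand, where it is null-homotopic. So the spheres have simply connected complement.

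Choose immersed dual spheres, and remove their intersections by tubing into parallel copies of the original spheres. This splits off one $S^2$-bundle for each arc. With the blow-up, we obtain $\Sigma$ once the genus of $J$ is large. This proves (1).

The annuli $[0,1/3]\times b$ and $[2/3,1]\times c$, capped by the vanishing discs, are disjoint embedded discs that meet $E_0$ only in their boundaries. Their meridians die in the two summands, so the complement of $E_0$ and these discs is still simply connected. Let $E$ be obtained by ambient surgery of $E_0$ along the two discs. Its complement arises from the previous one by adding $2$-handles. This proves (2).

The manifold $E$ is obtained from $Y-\nu a$ by integral surgeries on $b$ and $c$. By slam dunks, it is the exterior of $x$ in the manifold obtained by surgeries on $y$ and $z$ whose coefficients are reciprocals of integers. As $y$ is an unknot split from $z$, this manifold is the homology sphere $Y'=S^3_{1/r}(J)$ for some $r\in\Z$.

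By Zeeman~\cite{Ze}, $J$ is the equatorial section of an unknotted sphere in $S^4$. Reglue a neighbourhood of this sphere by the $r$-th power of the Gluck rotation about its poles. This gives $S^4$ again and turns the equatorial $S^3$ into $Y'$. Each side of $Y'$ is a slice disc exterior with its meridian killed, so it is simply connected. Hence $S^4-E$ is simply connected, and $S$ bounds the solid torus $\nu x\subset Y'$. This proves (3).
\end{proof}

\subsection{Construction of $S_\PP$}

Let $\PP=\{p_1,p_2,\dots\}$. To distinguish this construction from that of $R'$, we write $U_m$ for the balls and $P_m$ for the pieces. We begin with $U_1=V_1\subset\R^4$ and $P_1=M_1$.

Suppose that we have a ball $U_m\subset\R^4$ embedded in $P_m$. Choose round balls $B\subset\Int B'$ with $U_m\subset\Int B$, and let $L$ be a larger open round ball. By Lemma~\ref{extend} the embedding extends to $f:L\to P_m\es\Sigma$, where we may take $b_2^+(\Sigma)>0$.

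Let $N^m_n$ and $E$ be given by Lemma~\ref{family} for this $\Sigma$. Joining $\Sigma\subset N^m_0$ to $\del P_m$ by a tube, we regard $f$ as an embedding in $P_m+N^m_0$. Apply Case I of Proposition~\ref{step}, with $Q$ empty, $N(G)=E\times[0,1]$, and $W$ the union of $N^m_0$ with a tube to the boundary.

We obtain a ball $V^+\subset\R^4$ embedded in $P_m+N^m_0+n\F$. It contains $U_m$ and $S$ disjointly. It also contains a \emph{smooth} ball $B_1\supset U_m$, which $S$ may cross.

Now perform the surgery on $S$ that kills $\mu+p_m\lambda$. The torus $S$ is unknotted in $\R^4$, so the surgery turns $\R^4$ into $\R^4$, by Montesinos~\cite{Mo}. By the Schoenflies theorem it turns $V^+$ into a ball $U_{m+1}\subset\R^4$. This ball contains $U_m$ and is embedded in
$$P_{m+1}=P_m+N^m_{p_m}+n\F.$$

Let $S_\PP$ be the union of the balls $U_m$. It is a small homeomorph containing $K$.

\begin{proof}[Proof of Theorem~\ref{primes}]
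Let $p=p_m$, and let $C\subset R'_Z\es S_\PP$ be a compact submanifold containing $U_{m+1}$ in its interior. Suppose that $C$ is embedded in a closed simply connected $X$ with $b_2^+>1$. Undoing the last surgery gives a simply connected manifold $X_0\supset V^+$.

By (c), $X$ is $p$-null if and only if $X_0$ is. Likewise $X_Z$ is $p$-null if and only if $(X_0)_Z$ is. In $X_0$, the manifold $K$ lies in the smooth ball $B_1$. So $(X_0)_Z$ is the connected sum of $X_0$ with a homotopy sphere, and it has the same invariants by (b). Thus $K$ is invisible mod $p$.

Now let $p\notin\PP$. Any compact subset of $R'_Z\es S_\PP$ embeds in the piece $(M_m)_Z+P_m$ for some $m$. Let $X$ be the corresponding closed manifold. It contains the block $Q_0\subset M_0\subset P_m$, so it is $p$-null by (b).

On the other hand, $X_Z$ is built from copies of $\F$ and the pieces $N^l_{p_l}$ with $l<m$. If all the parameters $p_l$ are replaced by $1$, we obtain a symplectic manifold. If any one of them is replaced by $0$, the invariants vanish by (b), whatever the values of the others. By (a) and repeated use of (c), $X_Z$ has an invariant equal to $\pm p_1\cdots p_{m-1}$. So $X_Z$ is not $p$-null, and $K$ is not invisible mod $p$.
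\end{proof}

\subsection{Proof of the main theorem}

Given $R$, put $R_\PP=R'\es S_\PP$. As $S_\PP$ is small, $R_\PP$ is compactly equivalent to $R'$, and hence to $R$.

Every ball in $R_\PP$ containing the copy of $K$ in $R'$ embeds, rel this copy, in $R'$ and hence in some $M_m$. The piece $M_m$ contains $Q_0$, and $(M_m)_Z$ is symplectic. So $HE(R_\PP)\ne0$ by Lemma~\ref{nonzero}.

An embedding of $K\sqcup K$ in a homeomorph determines a set of primes: replace the first copy by $Z$, and take the primes modulo which the second copy is invisible. This set depends only on the isotopy class of the embedding, and there are only countably many isotopy classes. Thus each homeomorph gives rise to only countably many sets of primes, even if we allow both of its orientations.

By Theorem~\ref{primes}, $R_\PP$ gives rise to $\PP$. Hence each diffeomorphism type occurs among the $R_\PP$ for at most countably many $\PP$. Since there are continuum many infinite sets of primes, Theorem~\ref{main} follows.\qed

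\end{document}
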